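\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=0.8in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lemma}[teor]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ou}{\mathcal{O}}
\newcommand{\In}{\mathcal{I}}
\newcommand{\Hu}{\mathcal{H}^1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\dist}{dist}

\title{Disks and annuli maximize the first Robin eigenvalue in the plane\\ for every negative boundary parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the problem, going back to Bareket (1977), of maximizing the first Robin eigenvalue of the Laplacian $\lambda_\beta(\Omega)$ among planar domains of given area. For every $\beta<0$, and with no restriction on the shape or the topology of $\Omega$, we show that the maximum is attained, and that every maximizer is a disk or a concentric annulus. The maximizers were previously known only up to the value of $|\beta|$ at which the disk stops being optimal.
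\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded domain (a connected open set) of class $C^2$, with outer unit normal $\nu$, and let $\beta\in\R$. The Robin eigenvalue problem on $\Omega$ is
\[
\begin{cases}-\Delta u=\lambda u&\text{in }\Omega,\\ \dfrac{\partial u}{\partial\nu}+\beta u=0&\text{on }\partial\Omega.\end{cases}
\]
Its lowest eigenvalue is simple, has the sign of $\beta$, and is given by
\begin{equation}\label{robin}
\lambda_\beta(\Omega)=\min_{v\in H^1(\Omega)\setminus\{0\}}\frac{\displaystyle\int_\Omega|\nabla v|^2\,dx+\beta\int_{\partial\Omega}v^2\,d\Hu}{\displaystyle\int_\Omega v^2\,dx}.
\end{equation}

For $\beta>0$ the ball minimizes $\lambda_\beta$ at fixed volume, by the theorems of Bossel \cite{Bo} and Daners \cite{Da}. For $\beta<0$ the natural problem is to maximize. Under a perimeter constraint the answer is again the ball. This was proved by Antunes, Freitas and Krej\v{c}i\v{r}\'ik in the plane \cite{AFK}, by Bucur, Ferone, Nitsch and Trombetti for convex sets \cite{BFNT}, and recently by Zhao for all Lipschitz sets \cite{Zh}. Curved versions are due to Khalile and Lotoreichik for surfaces \cite{KL}, and to Acampora, Celentano, Cristoforoni, Nitsch and Trombetti for convex subsets of the sphere \cite{ACCNT}.

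\medskip
The original question, raised by Bareket \cite{Ba}, concerns the area constraint, and she conjectured that the disk is optimal. Ferone, Nitsch and Trombetti \cite{FNT} showed that it is a local maximizer. Freitas and Krej\v{c}i\v{r}\'ik \cite{FK} proved the conjecture for small $|\beta|$, but found that annuli beat the disk for large $|\beta|$ (see \cite{GKP} for small $|\beta|$ and convex sets in higher dimension). On the basis of numerical experiments, Antunes, Freitas and Krej\v{c}i\v{r}\'ik \cite{AFK} conjectured that annuli, with radii depending on $\beta$, are then the maximizers. Bucur and Cito \cite{BC} obtained the existence of maximizers in a relaxed class of sets.

The closest result to ours is the computer-assisted theorem of Dai, Sun and Zhang \cite[Theorem 1.1]{DSZ}. It gives a constant $\beta_c=4.1115\ldots$ with the following properties, among Lipschitz domains of area $\pi$. The disk is the only maximizer for $-\beta_c<\beta<0$, it ties with one annulus at $\beta=-\beta_c$, and it is not a maximizer for $\beta<-\beta_c$. That theorem does not identify the maximizers beyond the threshold.

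\medskip
The purpose of this paper is to settle the planar problem for all values of the parameter.

\begin{teor}\label{main}
Let $\beta<0$ and let $\Omega\subset\R^2$ be a bounded domain of class $C^2$. For $a>0$ let $A_a=\{a^2<|x|^2<a^2+|\Omega|/\pi\}$, and let $A_0$ be the disk of area $|\Omega|$. Then
\begin{equation}\label{ineq}
\lambda_\beta(\Omega)\le\max_{a\ge0}\lambda_\beta(A_a),
\end{equation}
and equality holds if and only if $\Omega$ is a translate of a set $A_a$ attaining the maximum.
\end{teor}

In particular, for $|\beta|\sqrt{|\Omega|/\pi}>\beta_c$ the maximizers are concentric annuli. We use \cite{DSZ} only when $|\beta|\sqrt{|\Omega|/\pi}<4$. The remaining range follows by scaling from the next theorem, whose proof is independent of \cite{DSZ} and needs no computer.

\begin{teor}\label{dual}
Let $0.88\le\alpha<1$, and let $m$ be the least area of a disk or concentric annulus $S$ with $\lambda_{-\alpha}(S)=-1$. If $\Omega\subset\R^2$ is a bounded domain of class $C^2$ with $\lambda_{-\alpha}(\Omega)\ge-1$, then $|\Omega|\ge m$. Equality forces $\Omega$ to be a disk or a concentric annulus.
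\end{teor}

The method of parallel coordinates \cite{PW,FK}, which is also the one used in \cite{BFNT,ACCNT}, gives test functions that are constant on the outer boundary. Such functions see only its length, and this is not enough under an area constraint. We let the boundary values grow where the curvature is large. The proof has four ingredients:
\begin{enumerate}[label=(\roman*)]
\item an enclosure of $\Omega$ whose curvature is bounded from below;
\item parallel coordinates starting at a variable height, which we control by attaching a negatively curved collar to the domain;
\item an obstacle problem on the boundary curve that selects the height, together with the isoperimetric inequality for an associated curve of centers;
\item an estimate that treats the deep inlets of $\Omega$ as holes.
\end{enumerate}
Several ideas come from earlier work. The constraint $v\ge1$ on test functions, which separates the outer boundary from the holes, and a signed-area estimate for a curve carrying a direction field both appear in \cite{DSZ}, where the estimate is applied to level curves of $|\nabla\log u|$. Inequality \eqref{hull} is a penalized form of Zhao's inequality for minimizing hulls \cite[Lemma 3.2]{Zh}. Combining inner and outer parallels goes back to Hersch \cite{He}.

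\medskip
Section \ref{tools} contains the estimates on radial solutions and the geometric tools. Theorems \ref{main} and \ref{dual} are proved in Section \ref{proofs}. In Section \ref{remarks} we comment on Lipschitz domains and on what remains open.

\section{Notation and tools}\label{tools}

We write $P(\cdot)$ for the perimeter, $t^\pm$ for the positive and negative parts of $t$, and $I_\nu,\mathsf K_\nu$ for the modified Bessel functions. We fix $0.88\le\alpha<1$ and set
\[
T=1-\alpha^2,\qquad \ell=\artanh\alpha,\qquad R_*=\frac\alpha T+\frac1{2\alpha}=\frac{1+\alpha^2}{2\alpha T}=\frac{\sinh2\ell+\coth\ell}2,\qquad R_\flat=0.999R_*.
\]
Then $T\le0.2256$, $\ell>1.3757$, $R_\flat>4.46$, $R_*\ge1/T$ and $\sinh^2\ell\ge R_*-1.04$.

\subsection{General notions}

For a Lipschitz function $v$ on the closure of a domain $G$, let
\[
\E(v)=|\nabla v|^2+v^2-1,\qquad \J_G(v)=\alpha\int_{\partial G}v^2\,d\Hu-\int_G\E(v)\,dx.
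\]
If $\lambda_{-\alpha}(G)\ge-1$, then $\J_G(v)\le|G|$ by \eqref{robin}, and equality with $v\not\equiv0$ implies $\Delta v=v$. Note that $\E(v)\ge0$ when $v\ge1$.

We use the following classical facts. For (i) see \cite{Ha} and \cite[Chapter 4]{SST}, and for (ii) see \cite{Na}. Part (iii) is Hurwitz's form of the isoperimetric inequality.

\begin{teor}\label{parallel}
\begin{enumerate}[label=(\roman*)]
\item Let $M$ be a smooth compact Riemannian disk with Gauss curvature $K_M$, and let $\delta=\dist(\cdot,\partial M)$. For a.e.\ $t\in(0,\max\delta)$,
\[
\Hu(\{\delta=t\})\le\Hu(\partial M)-2\pi t+\int_M\min\{t,\delta\}\,K_M .
\]
\item Let $D\subset\R^2$ be a Jordan domain with boundary of length $L$. For a.e.\ $t>0$, the set of points at distance $t$ from $\partial D$ has length at most $(L-2\pi t)^+$ inside $D$, and at most $L+2\pi t$ outside $D$.
\item A closed Lipschitz curve of length $X$ has signed area at least $-X^2/4\pi$.
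\end{enumerate}
\end{teor}

From now on, $\delta$ is the distance to the boundary of the Jordan domain $D$ under consideration.

\subsection{Radial solutions}

For $\rho\ge0$ let $u=u_\rho$ solve $u''+u'/r=u$ with $u(\rho)=1$ and $u'(\rho)=0$. The function $g=u'/u$ satisfies
\begin{equation}\label{riccati}
g'=1-g^2-g/r,
\end{equation}
and it increases from $0$ to $1$ on $[\rho,\infty)$. Let $R=R(\rho)>\rho$ be the point where $g=\alpha$. For $\rho>0$ let $a=a(\rho)$ be the first point to the left of $\rho$ where $g=-\alpha$, and put $a(0)=0$. Both radii are continuous and strictly increasing in $\rho$, with ranges $[R_0,\infty)$ and $[0,\infty)$, where $R_0=R(0)$. We use $\rho$, $R$ or $a$ as the parameter, as convenient. The disks and annuli with $\lambda_{-\alpha}=-1$ are $B_{R_0}$ and the sets $\{a<|x|<R\}$. Hence
\begin{equation}\label{defm}
m=\min_{\rho\ge0}\bigl(\Ou(R)+\In(a)\bigr),\qquad \Ou(R)=\pi(R^2-\rho^2),\quad \In(a)=\pi(\rho^2-a^2).
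\end{equation}
(The minimum exists by \eqref{support} below.) Define the following functions of $r$:
\begin{gather*}
F=u^2,\qquad Y=u^2-u'^2,\qquad \phi=uu'/r,\qquad \Lambda=Fg'-1=Y-\phi-1,\\
e=u^2+u'^2-1,\qquad E_0(r)=\int_\rho^re,\qquad E_1(r)=\int_\rho^rE_0 .
\end{gather*}
Differentiation gives
\begin{equation}\label{ident}
\begin{gathered}
Y'=2g\phi,\qquad (r\Lambda)'=\phi-1,\qquad (r^2\Lambda)'=r(Y-2),\qquad (r^2Y)'=2rF,\\
E_0=r(Y-1),\qquad E_1=r^2\Lambda+\frac{r^2-\rho^2}2=\frac{F-1}2+\int_\rho^rt\Lambda(t)\,dt .
\end{gathered}
\end{equation}
Outside Lemma \ref{traj}, \emph{the symbols $\Lambda,E_0,E_1$ without an argument denote the values at $r=R$}. We write $\Lambda_0$ for the value of $\Lambda$ when $\rho=0$, and we put $f=F(R)$, $y=Y(R)=Tf$ and $d=R-\rho$. Then
\begin{equation}\label{atR}
\frac{\alpha f}R=y-1-\Lambda,\qquad \alpha f-E_0=-R\Lambda,\qquad 1+\Lambda=y\Bigl(1-\frac\alpha{RT}\Bigr).
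\end{equation}

Let $D$ be a Jordan domain of perimeter $L$. Theorem \ref{parallel}(ii) and the coarea formula give
\begin{align}
\J_D\bigl(u(\max\{R-\delta,\rho\})\bigr)&\ge(\alpha f-E_0)L+2\pi E_1=\Ou(R)-R\Lambda(L-2\pi R)&&\text{if }L\ge2\pi R,\label{const}\\
\J_D\bigl(\cosh(\ell-\delta)^+\bigr)&\ge\ell L+\pi(\sinh^2\ell-\ell^2)&&\text{if }L\ge2\pi\ell.\label{flat}
\end{align}
On the other hand, $\J_{B_R}(v)\le\Ou(R)$ for every $v\ge1$, because $u$ is the ground state of the Neumann--Robin problem on $\{\rho<|x|<R\}$. Since $R_0\ge\ell$, we obtain
\begin{equation}\label{support}
\Ou(R)\ge2\pi\ell R,\qquad \Ou(R)\ge\pi R_0^2-\pi\Lambda_0(R^2-R_0^2).
\end{equation}
The second inequality uses $\Lambda_0>0$, which is checked below.

\begin{lemma}\label{traj}
For $r>\rho$, the functions $e(r)$ and $(Y(r)-1)/r^2=E_0(r)/r^3$ are nondecreasing. Moreover $u(r)\le\cosh(r-\rho)$ and $r\Lambda(r)\le\phi(r)/1.3$.
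\end{lemma}

\begin{proof}
The function $r/\sqrt{r^2+4}$ is a supersolution of \eqref{riccati}, so it bounds $g$ from above. With $s=\sqrt{1-g^2}$ this reads $g/r\le s/2$. Thus $u/2\le u''\le u$, which gives the claims on $e$ and $u$. It also gives $2u'^2\ge u^2-1$, that is, $rY'\ge2(Y-1)$.

Next, $g'\ge s^2-s/2$. Integrating $d\log F=2g\,dg/g'$, we find $F\le(2s-1)^{-2}$ as long as $s>1/2$. Therefore
\[
\phi\le\frac{s}{2(2s-1)^2}\quad\text{if }s>\tfrac12,\qquad
\frac{\phi'}\phi=\frac{1+g^2}g-\frac2r\ge h(s):=(2+s)\sqrt{\frac{1-s}{1+s}} .
\]
Both bounds decrease in $s$. We check that $\phi\,(1-h/1.3)\le1$.
\begin{itemize}
\item For $s\le0.6$ we have $h\ge1.3$.
\item For $0.6\le s\le0.7$ we have $\phi\le7.5$ and $h\ge1.134$.
\item For $0.7\le s\le5/6$ we have $\phi\le2.19$ and $h\ge0.85$.
\item For $s\ge5/6$ we have $\phi\le1$.
\end{itemize}
By \eqref{ident}, $\phi/1.3-r\Lambda$ is therefore nondecreasing, and it is nonnegative at $r=\rho$.
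\end{proof}

Testing $B_{R_0}$ with $e^{\alpha|x|}$ gives $R_0/(1-e^{-2\alpha R_0})\ge R_*$. Since $e^{-2\alpha R_\flat}<0.001$, we get
\[
R_0\ge R_\flat>4.46 .
\]
For $\rho=0$, Lemma \ref{traj} gives $Y\ge1+r^2/4$, so $R_0^2\Lambda_0\ge R_0^4/16-R_0^2/2>0$. For large $\rho$ the function $\phi$ is small on $[\rho,R]$, so $\Lambda<0$. \emph{Let $R_1>R_0$ be the first value of $R$ at which $\Lambda=0$.} We shall use the quantities
\[
\theta=\frac{2\alpha R\Lambda}{y-1},\qquad \chi=\frac1{y-1}-\frac{1-\theta}{2\alpha R}.
\]

\begin{lemma}\label{bounds}
We have $R_0\le R_*+0.13$ and $R_1\le1.2R_*$. For $R_0\le R\le R_1$,
\[
y\ge4,\qquad \frac\alpha R\ge\frac{3T}4,\qquad d\ge2,\qquad 0\le\theta\le1.065,\qquad \chi\le\bar\chi:=0.344(1-\theta)^++0.029\,\theta .
\]
\end{lemma}

\begin{proof}
First let $R=R_1$. The function $r^2\Lambda(r)$ vanishes at $\rho$ and at $R$, and its derivative $r(Y-2)$ changes sign once, from negative to positive. So $\Lambda(r)\le0$ in between, and $((Y-1)/F)'=-2g\Lambda(r)/F\ge0$. Put $\sigma=\Ou(R)/2\pi R=d(1-d/2R)$. By \eqref{ident} and \eqref{atR},
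\[
R\sigma=E_1\le\frac{y-1}f\int_\rho^RrF\,dr=\frac\alpha{2R}\bigl(R^2(y-1)+2R\sigma\bigr).
\]
Consequently
\begin{equation}\label{boot}
y\ge1+2\sigma\Bigl(\frac1\alpha-\frac1R\Bigr),\qquad \frac\alpha R=T\Bigl(1-\frac1y\Bigr),\qquad \cosh^2d\ge\frac yT .
\end{equation}
Suppose $y<4$. Then $R>5.2$ and $1/\alpha-1/R>(1+3\alpha^2)/4\alpha>0.944$. From $\sigma\ge\ell$ we get $y>3.59$. This gives $d>2.06$ and $\sigma>1.65$, and then $y>4.1$, a contradiction. Hence $y\ge4$.

Suppose $R>1.2R_*$. By \eqref{boot} this means $y<(6-3T)/(1+2T)$, which forces $T<2/11$ and $y<6-11T$. We also have $R>1.2/T$ and $1/\alpha-1/R\ge1-T/3$. Finally $d\ge d_0:=3-5T$, because $T\cosh^2d_0\le e^5/40+0.1<4$. Thus
\[
y\ge1+2d_0\Bigl(1-\frac{d_0T}{2.4}\Bigr)\Bigl(1-\frac T3\Bigr)\ge7-19.6T+25T^2>6-11T,
\]
which is again a contradiction.

Now let $R\le R_1$. Then $\alpha/R\ge\alpha/R_1\ge3T/4$, so $y\ge4$ by \eqref{atR}, and $d\ge2$ because $\cosh^2d\ge4/T$. Lemma \ref{traj} gives $\int_\rho^Rr\Lambda(r)\,dr\le0.77\int_\rho^R\phi=0.77(R\Lambda+d)$. Hence, by \eqref{ident},
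\[
R^2\Lambda\le\frac{R(y-1-\Lambda)}{2\alpha}+0.77R\Lambda-d\Bigl(R-\frac d2-0.77\Bigr).
\]
For $2\le d\le R$ we have $d(R-d/2-0.77)\ge2(R-1.77)$, by concavity in $d$. Therefore
\[
\theta\Bigl(1-\frac{0.27}R\Bigr)\le1-\frac{4\alpha}{y-1}\Bigl(1-\frac{1.77}R\Bigr).
\]
As $R>4.46$, this implies $\theta\le1.065$ and
\[
\chi\le\frac{1-\theta}{4\alpha}\Bigl(\frac R{R-1.77}-\frac2R\Bigr)+\frac{0.27\,\theta}{4\alpha(R-1.77)}\le\bar\chi,
\]
because the expression in the large parentheses lies in $(0,1.21)$.

Lastly, for $R=R_0$ we use \eqref{atR} and $I_0(4.4)>15.7$:
\[
R_0-R_*=\frac{R_0(1+\Lambda_0)}y-\frac1{2\alpha}\le\frac{R_0}{y-1}+\frac{\theta-1}{2\alpha}\le\frac{R_0^2}{\alpha I_0(R_0)^2}+0.037<0.13 .\qedhere
\]
\end{proof}

\begin{lemma}\label{inner}
The ratio $\In(a)/a^2$ is strictly decreasing, and $\In(a)\le2\pi\ell a$. If $\rho>0$ and $R(\rho)\le R_1$, then $F(a)\le0.73/T$.
\end{lemma}

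\begin{proof}
Let $G=-g$ on $[a,\rho]$. In the variable $s=r/a$ we have $dG/ds=-a(1-G^2)-G/s$, with $G=\alpha$ at $s=1$. So the zero $\rho/a$ of $G$ decreases strictly with $a$. Next,
\[
(r\artanh G)'=\artanh G-\frac G{1-G^2}-r\le-r,
\]
which integrates to $\In(a)\le2\pi\ell a$.

Let $\mu=Fg'=Y+GF/r$, so that $\mu\ge Y$ and $\mu>0$. By \eqref{ident}, $d\mu/dG=F(2\mu-Y)/r\mu\ge1/\rho$. Hence $\mu\ge1+G/\rho$ and $1/\mu\le1-G/(\rho+\alpha)\le1-G/R$. Since $d(1/F)/dG=-2G/\mu$,
\[
\frac1{F(a)}\ge T+\frac{2\alpha^3}{3R}\ge T\Bigl(1+\frac{\alpha^2}2\Bigr)\ge\frac T{0.73}.\qedhere
\]
\end{proof}

Let us set
\[
\kappa_*=2\alpha-\frac1{R_*}=\frac{4\alpha^3}{1+\alpha^2},\qquad \eta=\frac1{\kappa_*R_\flat}\le0.146 .
\]

\begin{lemma}\label{upperm}
We have $m\le2\pi\ell R_\flat(2.74-6.3\eta)+\pi(\sinh^2\ell-\ell^2)$.
\end{lemma}

\begin{proof}
It is enough to show that
\begin{equation}\label{goalm}
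\frac m{2\pi}\le\ell\Bigl(2.737R_*-\frac{6.3}{\kappa_*}\Bigr)+\frac{R_*-1.04-\ell^2}2 .
\end{equation}

\emph{Case $R_*\le7$.} Here $\ell^2\le2.65$ and $6.3/\kappa_*\le4.11$. Since $R_*$ is a convex function of $\ell$, interpolating between the endpoints gives $\ell\ge0.933+0.099R_*$. We use $m\le\pi(R_*+0.13)^2$. Then \eqref{goalm} follows from $0.2291R_*^2-2.516R_*+5.7\le0$, which holds at $R_*=4.46$ and at $R_*=7$, and hence in between.

\emph{Case $R_*\ge7$.} Here $\ell\ge1.626$, $6.3/\kappa_*\le3.69$ and $\zeta:=1-\alpha\le0.0745$. The number $x=1/2R_*$ satisfies $0.959\zeta\le x\le\zeta-\zeta^2/2$. Put
\[
b=1.25R_*,\qquad h=2\ell+0.6\le0.56R_*,\qquad a=b-h,\qquad w=\frac1{2a}\in[0.8x,1.45x],
\]
and $\gamma=\sqrt{1-w^2}\ge1-0.51w^2$. We claim that the solution of \eqref{riccati} with $g(a)=-\alpha$ has $g(b)\ge\alpha$. The function $G=g+1/2r$ satisfies $G'=1-1/4r^2-G^2\ge\gamma^2-G^2$ for $r\ge a$. So it suffices to check that
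\[
2\gamma h\ge\log\frac{(\gamma+\alpha+0.8x)(\gamma+\alpha-w)}{(\gamma-\alpha-0.8x)(\gamma-\alpha+w)} .
\]
The numerator is at most $(1+\alpha)^2$. The denominator is at least
\[
(0.2\zeta+0.4\zeta^2-0.51w^2)(\zeta+w-0.51w^2).
\]
This product is log-concave in $w$. At the two endpoints it is at least $0.2\cdot1.74\,\zeta^2$ and $0.149\cdot2.31\,\zeta^2$, so it exceeds $\zeta^2/3$. The logarithm is therefore at most $4\ell+1.1$, while $(1-\gamma)h\le0.03$. This proves the claim.

It follows that $m\le2\pi h(b-h/2)$. Now \eqref{goalm} reduces to
\[
(0.237\ell-0.25)R_*+1.5\ell^2-2.49\ell-0.34\ge0,
\]
which holds for $\ell\ge1.626$ and $R_*\ge7$.
\end{proof}

\subsection{An enclosure with curvature bounded from below}

Boundary curves $\gamma(s)$ are parametrized counterclockwise by arc length. We denote their curvature by $k$, positive for disks, and write $\oint$ for the integral in $ds$. Let $\kappa_0=2\alpha-\frac14$.

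\begin{lemma}\label{enclosure}
Let $\Omega$ be a bounded $C^2$ domain. The functional $P(G)+\kappa_0|G|$ has a minimizer $\Omega^*$ among the sets $G\supset\Omega$, and $\Omega^*$ is a bounded $C^{1,1}$ domain. Let $D$ be the region enclosed by the outer boundary of $\Omega^*$, and let $W=\Omega^*\setminus\Omega$. Then $\partial D$ meets $\partial\Omega$, and $k\ge-\kappa_0$ a.e.\ on $\partial D$. For every Lipschitz function $h\ge0$,
\begin{equation}\label{hull}
\int_{\partial\Omega}h\,d\Hu\ge\int_{\partial D}h\,d\Hu+\int_W(\kappa_0h-|\nabla h|)\,dx .
\end{equation}
In particular, $\J_\Omega(v)\ge\J_D(v)$ for every Lipschitz $v\ge1$ on $\overline D$.
\end{lemma}

\begin{proof}
A bounded minimizer exists by the direct method. Since the obstacle is of class $C^2$, it is an almost minimizer of the perimeter, so its boundary consists of finitely many disjoint $C^1$ curves \cite[Part III]{Ma}. Locally these solve a one-dimensional obstacle problem, and hence they are $C^{1,1}$ \cite{BK}. A component not containing $\Omega$ could be removed, so $\Omega^*$ is connected. Outward variations give $k\ge-\kappa_0$, with equality away from $\partial\Omega$. As $\oint k=2\pi$ on $\partial D$, this curve must meet $\partial\Omega$.

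Compare $\Omega^*$ with $\Omega\cup(W\cap\{h\le t\})$. For a.e.\ $t$ this gives
\[
\Hu(\partial\Omega\cap\{h>t\})+\Hu(W\cap\{h=t\})\ge\Hu(\partial\Omega^*\cap\{h>t\})+\kappa_0|W\cap\{h>t\}| .
\]
Integration in $t$ yields \eqref{hull}. For the last claim take $h=v^2$, and note that
\[
\E(v)+\alpha\kappa_0v^2-2\alpha v|\nabla v|\ge(T+\alpha\kappa_0)v^2-1\ge0 .\qedhere
\]
\end{proof}

\subsection{Parallel coordinates with variable height}

In this subsection $D$ is a $C^{1,1}$ Jordan domain with perimeter $L$, area $A$ and inradius $r_D$. Consider a function $z\in C^{1,1}(\partial D)$ with $z'=\sin\omega$ and $|\omega|<\pi/2$. We associate with it the unit vector and the turning rate
\[
N=\cos\omega\,\nu+\sin\omega\,\gamma',\qquad K=k+\omega' .
\]
Thus $N'=KN^\perp$ and $\oint K=2\pi$. We think of $z$ as the boundary value of a solution of the eikonal equation with gradient $N$. The signed length of its level curve at height $t$ is
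\[
S(t)=\int_{\{z>t\}}\bigl(\cos\omega-(z-t)K\bigr)\,ds .
\]
Rays issuing from different parts of $\partial D$ can interfere with one another. The next lemma bounds the cost of this.

\begin{lemma}\label{collar}
Assume that $K\ge-\kappa$ a.e., with $\kappa>0$. There is a Lipschitz function $\psi$ on $\overline D$, with $|\nabla\psi|\le1$ and $\psi\ge z$ on $\partial D$, that has the following property. Let $e\ge0$ be continuous and nondecreasing on $\R$, and suppose that $E_1(t)=\int_{-\infty}^t(t-t')e(t')\,dt'$ is finite. Then
\[
\int_De(\psi)\,dx\le\int_\R eS\,dt+\int_{-\infty}^{\max z-r_D}eS^-\,dt+\kappa\oint\bigl(E_1(\psi)-E_1(z)\bigr).
\]
\end{lemma}

\begin{proof}
We may assume that $\gamma$ and $z$ are smooth. Indeed, after mollifying both, the functions $K$ converge boundedly a.e.\ and satisfy $K\ge-\kappa-o(1)$, and the functions $\psi$ subconverge uniformly.

Fix $H>\max z$. Let $\xi_\eps$ be a smooth concave function with $\xi_\eps(t)=t$ near $0$, constant for $t\ge\eps$. Attach to $D$ the collar $\mathcal C=\{(s,t):z(s)\le t\le H\}$ with the metric
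\[
dt^2+j^2ds^2,\qquad j=\cos\omega+(K+\kappa)(t-z)-\kappa\,\xi_\eps(t-z).
\]
For small $\eps$ we have $j>0$. Near $\partial D$ this is the Euclidean metric in the coordinates $\gamma+(t-z)N$. So $M=\overline D\cup\mathcal C$ is a smooth Riemannian disk. Its curvature measure is $\kappa\,\xi_\eps''(t-z)\,dt\,ds$, which tends to $-\kappa\,ds$ on $\partial D$ as $\eps\to0$.

Let $\psi=H-\dist_M(\cdot,\partial M)$. Then $\psi\ge t$ on $\mathcal C$, and $t_0:=\min\psi\le\max z-r_D$. Since $e$ is nondecreasing,
\[
\int_De(\psi)\le\int_Me(\psi)-\int_{\mathcal C}e(t).
\]
Apply the coarea formula and Theorem \ref{parallel}(i), and let $\eps\to0$ along a subsequence for which $\psi$ converges uniformly on $\overline D$. We get
\[
\int_De(\psi)\le\int_{t_0}^He(t)\Sigma(t)\,dt-\int_{-\infty}^He(t)\int_{\{z<t\}}j_0(s,t)\,ds\,dt,
\]
where $j_0=\cos\omega+(K+\kappa)(t-z)$ and
\[
\Sigma(t)=\oint\Bigl(j_0(s,H)-(H-t)K-\kappa\min\{H-t,H-\psi\}\Bigr)=\oint\bigl(j_0(s,t)+\kappa(\psi-t)^+\bigr).
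\]
For $t>t_0$ the factor multiplying $e(t)$ equals $S(t)+\kappa\oint\bigl((\psi-t)^+-(z-t)^+\bigr)$. For $t<t_0$ it is nonpositive, so it is bounded by the same expression with $S^+$ in place of $S$. Integrating in $t$ proves the lemma.
\end{proof}

We now select the height.

\begin{lemma}\label{obstacle}
Assume that $k\ge-\kappa_0$ a.e. Let $\kappa>\kappa_0$ and $R,Z>0$. There is a function $z$ as above, with $0\le z\le Z$, such that $p:=\cos\omega-RK$ satisfies, almost everywhere,
\[
p=\kappa R(1-\cos\omega)\ \text{ on }\{0<z<Z\},\qquad
\omega=0,\ p\ge0\ \text{ on }\{z=0\},\qquad
\omega=0,\ p\le0\ \text{ on }\{z=Z\}.
\]
Moreover $K\ge-\kappa$. Finally, with $\Phi=\oint\cos\omega$,
\begin{equation}\label{centers}
\oint p=\Phi-2\pi R,\qquad A\ge R\Phi-\pi R^2-\frac1{4\pi}\Bigl(\oint\sqrt{p^2+\sin^2\omega}\Bigr)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal K(\omega)=R^{-1}\cos\omega-\kappa(1-\cos\omega)$, and choose $\omega_0<\pi/2$ with $\mathcal K(\omega_0)<-\kappa_0$. Let $\Theta$ be smooth, with $1\le\Theta''\le C$ and $\Theta'=\arcsin$ on $[-\sin\omega_0,\sin\omega_0]$. Given $\xi\in C(\partial D)$, put $q=\mathcal K(\min\{|\xi|,\omega_0\})-k$ and minimize $\oint(\Theta(z')+qz)$ under the constraint $0\le z\le Z$. The function $\omega=\Theta'(z')$ is uniquely determined and vanishes somewhere. As the obstacles are constant, $|\omega'|\le\|q\|_\infty$. Hence the map $\xi\mapsto\omega$ is continuous with relatively compact range, and Schauder's theorem gives a fixed point.

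At the fixed point, $\omega'=q$ on $\{0<z<Z\}$. On the contact sets we have $\omega=\omega'=0$ a.e., with $q\ge0$ on $\{z=0\}$ and $q\le0$ on $\{z=Z\}$. On a component of $\{|\omega|>\omega_0\}$ we would have $\omega'=\mathcal K(\omega_0)-k<0$ and equal values at the two ends, which is impossible. So $|\omega|\le\omega_0$, and the stated conditions hold. Also $K=\mathcal K(\omega)$ or $K=k$ at almost every point, so $K\ge-\kappa$.

The curve of centers $\gamma-RN$ has velocity $\sin\omega\,N+pN^\perp$ and signed area $A-R\Phi+\pi R^2$. Thus \eqref{centers} follows from Theorem \ref{parallel}(iii).
\end{proof}

\section{Proof of the main theorem}\label{proofs}

Let $\Omega$ be a bounded $C^2$ domain with
\[
\lambda_{-\alpha}(\Omega)\ge-1,\qquad |\Omega|\le m .
\]
Let $\Omega^*$, $W$ and $D$ be given by Lemma \ref{enclosure}, and put $L=P(D)$ and $A=|D|$. Then
\begin{equation}\label{adm}
\J_D(v)\le|\Omega|\le\min\{m,A\}\qquad\text{for every Lipschitz }v\ge1 .
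\end{equation}
Applying this to large multiples of $v$, we get
\begin{equation}\label{hom}
\alpha\oint v^2\le\int_D(|\nabla v|^2+v^2)\qquad\text{for every Lipschitz }v>0\text{ on }\overline D.
\end{equation}
The first step is an a priori bound on the isoperimetric ratio of $D$.

\begin{lemma}\label{apriori}
We have $L\ge2\pi R_0$. If $A<\pi R_1^2$, then $L\le1.18\sqrt{4\pi A}$.
\end{lemma}

\begin{proof}
Let $r=L/2\pi$ and test \eqref{hom} with $I_0(r-\delta)$. By Theorem \ref{parallel}(ii) we get $\alpha\le I_1(r)/I_0(r)$, so $r\ge R_0$. Next, \eqref{flat}, \eqref{adm} and Lemma \ref{upperm} give
\begin{equation}\label{Lmax}
\frac L{2\pi R_\flat}-1\le\eps_0:=1.74-6.3\eta .
\end{equation}

Apply Lemma \ref{obstacle} with $R=R_\flat$, $\kappa=\kappa_*$ and $Z$ large. Let $\psi$ be given by Lemma \ref{collar}, and take $v=e^{\alpha\psi}$ and $e(t)=(1+\alpha^2)e^{2\alpha t}$. Then $\alpha e^{2\alpha t}=\kappa_*E_1(t)$. So the last term in Lemma \ref{collar} is exactly compensated by the excess of $\psi$ over $z$ in the boundary integral. Since $S^+(t)\le\int_{\{z>t\}}(\cos\omega-(z-t)K)^+$, inequality \eqref{hom} gives
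\[
0\ge\oint E_1(z)\Bigl[\kappa_*(1-\cos\omega)-\frac{\cos\omega}{R_*}+K-K^+\exp\Bigl(-\frac{2\alpha\cos\omega}{K^+}\Bigr)\Bigr].
\]
We examine the bracket on the three parts of the boundary.
\begin{itemize}
\item On $\{0<z<Z\}$ we have $K\le\cos\omega/R_\flat$, so the bracket is at least $\cos\omega\bigl((1-e^{-2\alpha R_\flat})/R_\flat-1/R_*\bigr)\ge0$.
\item On $\{z=Z\}$ we have $1/R_\flat\le K\le\|k\|_\infty$. The function $K(1-e^{-2\alpha/K})$ has positive derivative, so the bracket is at least $cp^-$, with $c>0$ independent of $Z$.
\item On $\{z=0\}$ it is bounded independently of $Z$.
\end{itemize}
Hence $\oint p^-\to0$ as $Z\to\infty$.

Along a subsequence, $\Phi\to2\pi R_\flat(1+\eps)$ and $\oint p^+\to2\pi R_\flat\eps$ for some $\eps\ge0$. Since $0\le1-\cos\omega\le\eta p^+$, we have
\[
\eps\le\frac L{2\pi R_\flat}-1\le s:=(1+\eta)\eps,\qquad \sin^2\omega\le\eta p^+(2\cos\omega+\eta p^+).
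\]
By the Cauchy--Schwarz inequality,
\[
\oint\sqrt{p^2+\sin^2\omega}\le\oint p^-+\Bigl(\oint p^+\Bigr)^{1/2}\Bigl((1+\eta^2)\oint p^++2\eta\Phi\Bigr)^{1/2}.
\]
In the limit, \eqref{centers} becomes
\[
\frac A{\pi R_\flat^2}\ge\Psi(\eps):=1+2(1-\eta)\eps-(1+\eta)^2\eps^2\ge1+1.49s-s^2 .
\]
The function $\Psi$ is concave, and it exceeds $1.449$ when $s=0.42$. Also, for $\eta\le0.146$,
\[
\Psi(\eps_0)\ge1.4524-0.2112\eta+13.7\eta^2-57.5\eta^3-39.7\eta^4>1.449 .
\]
If $A<\pi R_1^2$, then $A<1.443\,\pi R_\flat^2$ by Lemma \ref{bounds}. Since $\eps\le\eps_0$ by \eqref{Lmax}, it follows that $s<0.42$. Therefore
\[
\frac{L^2}{4\pi A}\le\frac{(1+s)^2}{1+1.49s-s^2}\le\frac{1.42^2}{1.4494}<1.18^2 .\qedhere
\]
\end{proof}

For $R<R_1$ we have $\Lambda>0$, and the bound \eqref{const} deteriorates as $L$ grows. The next lemma is the core of the proof: it shows that a variable height more than makes up for this loss.

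\begin{lemma}\label{key}
Let $R_0\le R<R_1$, and assume that $A\le\pi R^2$ and $2\pi R<L\le1.18\sqrt{4\pi A}$. Then there is a Lipschitz function $v$ such that
\begin{equation}\label{good}
v\ge1\ \text{ and }\ |\nabla v|\le\alpha v\ \text{ in }D,\qquad v^2\ge f\ \text{ on }\partial D,
\end{equation}
and $\J_D(v)>\Ou(R)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: the test function.} Write $L=2\pi R(1+\eps)$ and $\tau=\sqrt{2\eps}$, so that $\eps\le0.18$ and $0<\tau\le0.6$. Define $Z$ by
\[
e^{2\alpha Z}=1+3\theta\tau,\qquad\text{so that}\qquad Z\le\min\{0.61,\ 3\theta\tau/2\alpha\}.
\]
Let $\kappa=2\alpha-0.24$, and let $z$ and $\psi$ be given by Lemmas \ref{obstacle} and \ref{collar}. Put $v=U(\psi)$, where
\[
U(t)=u(\max\{R+t,\rho\})\quad\text{for }t\le0,\qquad U(t)=\sqrt f\,e^{\alpha t}\quad\text{for }t\ge0 .
\]
Then \eqref{good} holds. In this proof we regard $F=U^2$, $e=U^2+U'^2-1$ and the primitives $E_0(t)$, $E_1(t)$ as functions of $t=r-R$. Thus $E_0(0)=E_0=R(y-1)$ and $E_1(0)=E_1$.

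For $t\ge0$ we have
\begin{equation}\label{shadow}
\alpha F'(t)\ge\kappa E_0(t).
\end{equation}
Indeed, $\alpha F'(0)/E_0=2\alpha-\theta/R\ge\kappa$, and $\alpha F''\ge\kappa_*e\ge\kappa e$. By \eqref{shadow}, the boundary integral absorbs the last term in Lemma \ref{collar}, and so
\[
\J_D(v)\ge\oint\bigl(\alpha F(z)-E_0(z)\cos\omega+E_1(z)K\bigr)-\mathcal R,\qquad \mathcal R=\int_{-\infty}^{Z-r_D}eS^-\,dt .
\]
Let $Q(t)=E_1(t)-E_1$ and $\Xi(t)=\alpha F(t)-E_0(t)+R\Lambda+Q(t)/R$, so that $\Xi(0)=0$. Substituting $K=(\cos\omega-p)/R$, we can write the boundary integral as
\[
\Ou(R)-R\Lambda(\Phi-2\pi R)+\oint\Bigl(\alpha F(z)(1-\cos\omega)+\Xi(z)\cos\omega-\frac{pQ(z)}R\Bigr).
\]
On $\{0<z<Z\}$, \eqref{shadow} gives $pQ(z)/R\le\alpha(F(z)-f)(1-\cos\omega)$. Define $b,x\ge0$ by
\[
L-\Phi=2\pi Rb,\qquad \oint p^-=\pi Rx .
\]
We arrive at
\begin{equation}\label{gain}
\J_D(v)-\Ou(R)\ge-2\pi R^2\Lambda(\eps-b)+2\pi R\alpha fb+\pi Q(Z)x-L\max_{[0,Z]}\Xi^--\mathcal R .
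\end{equation}

\textbf{Step 2: the profile.} For $t\ge0$ put $q=e^{2\alpha t}$. By \eqref{atR}, $e(0)=(y-1)(2\alpha R+1-\theta)$. Since $e(t)\ge e(0)q$,
\[
E_0(t)\ge E_0+\frac{e(0)}{2\alpha}(q-1)\ge0.99E_0q,\qquad
-\Xi'(t)=yq-1-\frac{E_0(t)}R\le(y-1)\chi\,(q-1).
\]
We integrate, using $\theta E_0=2\alpha R^2\Lambda$ and $w-\log(1+w)\le w^2/(2+w)$ for $w\geq 0$. This gives
\[
Q(Z)\ge2.97\,\tau R^2\Lambda,\qquad \max_{[0,Z]}\Xi^-\le R\Lambda\,\frac{9\theta\bar\chi\,\tau^2}{2+3\theta\tau}.
\]

\textbf{Step 3: the remainder.} We have $r_D\ge A/L\ge0.359R$, so $R+Z-r_D\le0.78R$. Also $\oint zK\le Z(\Phi+\pi Rx)/R$. Hence, for $t<0$,
\[
S(t)\ge2\pi(R+t-r_0),\qquad r_0=Z(1+\eps+x/2)+R(b-\eps).
\]
Therefore $\mathcal R\le2\pi\int_{-\infty}^{-0.22R}e(t)(r_0-R-t)^+dt$. By Lemma \ref{traj}, $E_0(t)\le E_0\,(1+t/R)^3$ for $-R\le t\le0$. So the last integral, as a function of $r_0$, is at most $E_0(r_0^+)^4/4R^3$ for $r_0\le R$, and it has slope at most $E_0/2$ everywhere. Since $r_0\le1.48Z+\frac Z2(x-\tau)^++R(b-\eps)^+$, we obtain
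\[
\frac{\mathcal R}{\pi R^2\Lambda}\le\frac{\alpha(1.48Z)^4}{\theta R^3}+\frac{\alpha Z}\theta(x-\tau)^++\frac{2\alpha R}\theta(b-\eps)^+
\le0.052\,\theta\tau^2+1.5\,\tau(x-\tau)^++\frac{2\alpha R}\theta(b-\eps)^+ .
\]
Put $\bar x=\min\{x,\tau\}$ and $\bar b=\min\{b,\eps\}$, and note that $1+\alpha f/R\Lambda=2\alpha R/\theta$. Then \eqref{gain} yields
\begin{equation}\label{gain2}
\frac{\J_D(v)-\Ou(R)}{\pi R^2\Lambda}\ge\frac{4\alpha R}\theta\,\bar b+2.97\,\tau\bar x-\tau^2\Bigl(1+0.052\,\theta+\frac{21.24\,\theta\bar\chi}{2+3\theta\tau}\Bigr).
\end{equation}

\textbf{Step 4: the geometry.} We claim that
\begin{equation}\label{xlow}
\bar x\ge\tau-\eps-\frac{2\bar b}\tau-\sqrt{2(1+\eps)\bar b}.
\end{equation}
This is clear if $b\ge\eps$ or $x\ge\tau$. Otherwise, \eqref{centers} and $A\le\pi R^2$ give
\[
\oint\bigl(|p|+|\sin\omega|\bigr)\ge2\pi R\sqrt{2(\eps-b)}\ge2\pi R\Bigl(\tau-\frac{2b}\tau\Bigr).
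\]
On the other hand, $\oint|p|=2\pi R(\eps-b+x)$ and $\oint|\sin\omega|\le\sqrt{2L(L-\Phi)}=2\pi R\sqrt{2(1+\eps)b}$. This proves \eqref{xlow}.

Insert \eqref{xlow} into \eqref{gain2}. The terms containing $\bar b$ are
\[
\Bigl(\frac{4\alpha R}\theta-5.94\Bigr)\bar b-2.97\,\tau\sqrt{2(1+\eps)\bar b}\ \ge\ -\frac{2.21(1+\eps)\theta\tau^2}{2\alpha R-2.97\theta}\ \ge\ -0.558\,\theta\tau^2 .
\]
Consequently
\[
\frac{\J_D(v)-\Ou(R)}{\pi R^2\Lambda\tau^2}\ge1.97-1.485\,\tau-0.61\,\theta-\frac{21.24\,\theta\bar\chi}{2+3\theta\tau}.
\]
The right-hand side is concave in $\tau$, so it is enough to check its positivity at $\tau=0$ and $\tau=0.6$.
\begin{itemize}
\item At $\tau=0$ it exceeds $0.3$, because $\theta\bar\chi\le0.094$.
\item At $\tau=0.6$, for $1\le\theta\le1.065$, it exceeds $0.2$, because $\theta\bar\chi\le0.033$.
\item At $\tau=0.6$, for $\theta\le1$, it is at least $(5.59\theta^2-6.59\theta+2.158)/(2+1.8\theta)$. The numerator has negative discriminant.\qedhere
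\end{itemize}
\end{proof}

It remains to account for $D\setminus\Omega$. Its shallow part lies where $v$ is large, and contributes in proportion to its area. Its deep part will be treated as a union of holes. Given $a>0$, let $\Gamma(s)=\In(s)$ for $s\le a$, and $\Gamma(s)=\In(a)s/a$ for $s\ge a$.

\begin{lemma}\label{holes}
Let $R_0<R\le R_1$, let $a$ be the corresponding inner radius, and let $v$ satisfy \eqref{good}. There are a set $H\Subset D$ of finite perimeter, disjoint from $\Omega$, with indecomposable components $H_j$ of perimeter $2\pi s_j$, and a Lipschitz function $w\ge v$, such that
\[
\J_\Omega(w)\ge\J_D(v)+\sum_j\Gamma(s_j)+0.265f\,|D\setminus(\Omega\cup H)| .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: the holes.} Let $F_0=0.73/T$, $F_*=0.8/T$ and $F_1=0.87/T$, and define $t_1$ by $4e^{-2\alpha t_1}=0.87$. By \eqref{good}, $v^2\ge(y/T)e^{-2\alpha\delta}$, so $v^2\ge F_1$ on $\{\delta\le t_1\}$. For $t\in(0,t_1)$, to be chosen later, set
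\[
l(t)=\Hu(W\cap\{\delta=t\}),\qquad V(t)=|W\cap\{\delta<t\}|,\qquad H=(D\setminus\Omega^*)\cup(W\cap\{\delta>t\}).
\]
Let $\Omega'=\Omega\cup(W\cap\{\delta<t\})$, which equals $D\setminus H$ up to a null set, and let $\Omega''=\Omega\cup(W\cap\{\delta>t\})$. For a.e.\ $t$ we have $P(\Omega')+P(\Omega'')\le P(\Omega)+P(\Omega^*)+2l(t)$. By the minimality of $\Omega^*$, also $P(\Omega'')\ge P(\Omega^*)+\kappa_0V(t)$. Hence
\begin{equation}\label{plug}
P(\Omega)-P(\Omega')\ge\kappa_0V(t)-2l(t).
\end{equation}

By \cite{ACMM}, $P(H)=\sum_jP(H_j)$, and each $H_j$ is contained in a Jordan domain $\hat H_j$ whose boundary lies, up to a null set, in the essential boundary of $H_j$. The set $\Omega$ is connected and reaches $\partial D$, so it is disjoint from $\hat H_j$. Let $a_j=\min\{s_j,a\}$, let $\rho_j$ be the corresponding value of $\rho$, and define
\[
v_j=u_{\rho_j}\bigl(\min\{a_j+\dist(\cdot,\hat H_j),\,\rho_j\}\bigr),\qquad w=\max\Bigl\{v,\ \sup_jv_j\Bigr\}.
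\]
Lemma \ref{inner} gives $v_j^2\le F_0$. By Theorem \ref{parallel}(ii), the level curve at distance $t'$ from $\hat H_j$ has length at most $2\pi(s_j+t')\le(s_j/a_j)\,2\pi(a_j+t')$. Therefore
\begin{equation}\label{onehole}
\alpha\,u_{\rho_j}(a_j)^2P(H_j)-\int_\Omega\E(v_j)\ge\frac{s_j}{a_j}\In(a_j)=\Gamma(s_j).
\end{equation}

\textbf{Step 2: splitting the boundary integral.} Let $h$ be the continuous piecewise linear function of $v^2$ that vanishes on $[0,F_0]$, has slope $1/2$ on $[F_0,F_1]$, and has slope $1$ afterwards. The difference $w^2-h$ equals $F_*$ on $\{\delta\le t_1\}$, and it is at least $v_j^2$ everywhere. Since $\Omega$ and $\Omega'$ coincide in $\{\delta>t\}$,
\[
\int_{\partial\Omega}(w^2-h)\,d\Hu\ge F_*L+\sum_ju_{\rho_j}(a_j)^2P(H_j)+F_*\bigl(P(\Omega)-P(\Omega')\bigr).
\]
We estimate $\int_{\partial\Omega}h$ by \eqref{hull}, and we use $\E(w)\le\E(v)+\sum_j\E(v_j)$. Together with \eqref{plug} and \eqref{onehole}, this gives
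\begin{equation}\label{total}
\J_\Omega(w)\ge\J_D(v)+\sum_j\Gamma(s_j)+\int_W\mathcal V\,dx+\alpha\kappa_0F_*V(t)-2\alpha F_*l(t),
\end{equation}
where $\mathcal V=\E(v)+\alpha\kappa_0h-\alpha|\nabla h|$.

\textbf{Step 3: the choice of $t$.} Let $c_0=T+\alpha\kappa_0=1+\alpha^2-\alpha/4\ge1.55$. Where $v^2\le F_0$ we have $\mathcal V\ge0$. Where $F_0<v^2<F_1$ we have $\mathcal V\ge\frac34v^2-1\ge0$. Where $v^2\ge F_1$ we have
\[
\mathcal V\ge Tv^2-1+\alpha\kappa_0(v^2-F_*)=c_0(v^2-F_*)-0.2>0 .
\]
In particular, on $\{\delta\le t_1\}$,
\[
\mathcal V\ge q(\delta)+\alpha\kappa_0F_*\Bigl(\frac y4-1\Bigr),\qquad q(t):=c_0F_*\bigl(5e^{-2\alpha t}-1\bigr)-0.2>0 .
\]
A direct integration gives
\[
\int_0^{t_1}q\,dt\ge\frac{F_*}{2\alpha}\,(2.386\,c_0-0.382\,T)\ge2\alpha F_* .
\]
So we can choose $t$ with $2\alpha F_*l(t)\le\int_0^{t_1}q\,l$. By the coarea formula, the last three terms in \eqref{total} then add up to at least
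\[
\alpha\kappa_0F_*\frac y4V(t)=0.2\,\alpha\kappa_0fV(t)\ge0.265fV(t).\qedhere
\]
\end{proof}

We can now conclude.

\begin{proof}[Proof of Theorem \ref{dual}]
We must show that, under the assumptions of this section, $|\Omega|=m$ and $\Omega$ is a disk or a concentric annulus.

Suppose first that $A\le\pi R_0^2$. By Lemma \ref{apriori}, $2\pi R_0\le L\le1.18\sqrt{4\pi A}$. If $L>2\pi R_0$, Lemma \ref{key} gives $\J_D(v)>\pi R_0^2\ge A$, which contradicts \eqref{adm}. So $L=2\pi R_0$. Now \eqref{const} and \eqref{adm} give $|\Omega|=A=\pi R_0^2=m$, and $\Omega$ is a disk by the isoperimetric inequality.

Suppose now that $A>\pi R_0^2$. Let $R=\min\{\sqrt{A/\pi},R_1\}$, and let $\rho,a>0$ be the corresponding radii. If $R<R_1$ and $D$ is not a disk, we take $v$ from Lemma \ref{key}, which applies by Lemma \ref{apriori}. Otherwise we take the function in \eqref{const}. In either case $v$ satisfies \eqref{good} and $\J_D(v)\ge\Ou(R)$, with strict inequality in the first case. Apply Lemma \ref{holes}, and put $c=0.265f$ and $V=|D\setminus(\Omega\cup H)|$. By \eqref{defm},
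\begin{gather}
\Ou(R)+\sum_j\Gamma(s_j)+cV\le\J_\Omega(w)\le|\Omega|\le m\le\Ou(R)+\In(a),\label{chain}\\
|H|+V=A-|\Omega|\ge\pi R^2-m\ge\pi\max\{a^2,\ R^2-R_0^2\}.\label{missing}
\end{gather}

We claim that
\begin{equation}\label{rate}
c>\frac{\In(a)}{\pi a^2}\qquad\text{or}\qquad c>\Lambda_0 .
\end{equation}
Assume that the first inequality fails. Then $1.06/T\le c\le2\ell/a$, by Lemmas \ref{bounds} and \ref{inner}. As $\ell T\le0.3104$ and $\ell^2T\le0.4271$, we find $\rho^2\le a^2+2\ell a<1.96$. Now
\[
u_\rho=\rho\,\mathsf K_1(\rho)\,I_0+\rho\,I_1(\rho)\,\mathsf K_0,\qquad \rho\,\mathsf K_1(\rho)\ge1.4\,\mathsf K_1(1.4)\ge1.4\,\mathsf K_{1/2}(1.4)>0.365 .
\]
Hence $c\ge0.035\,I_0(R_0)^2$. On the other hand, $\theta\le1.065$ gives $\Lambda_0\le1.065\,T I_0(R_0)^2/2\alpha R_0\le0.031\,I_0(R_0)^2$. This proves \eqref{rate}.

Suppose that $s_j<a$ for every $j$. By Lemma \ref{inner} and the isoperimetric inequality, $\Gamma(s_j)>|H_j|\,\In(a)/\pi a^2$. If $c>\In(a)/\pi a^2$, then \eqref{missing} gives $\sum_j\Gamma(s_j)+cV>\In(a)$, which contradicts \eqref{chain}. Otherwise $c>\Lambda_0$, and \eqref{chain}, \eqref{missing} and \eqref{support} give
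\[
|\Omega|\ge\Ou(R)+c(|H|+V)>\Ou(R)+\pi\Lambda_0(R^2-R_0^2)\ge\pi R_0^2\ge m,
\]
which is also a contradiction.

Thus some $s_j\ge a$, and equality holds throughout \eqref{chain}. It follows that $|\Omega|=m$, that $V=0$, and that $H$ has a single component, of perimeter $2\pi a$. By \eqref{missing}, $H$ is a disk of radius $a$ and $A=\pi R^2$. Moreover $\J_D(v)=\Ou(R)$, so $v$ is the function in \eqref{const}. Finally $\J_\Omega(w)=|\Omega|$, so $\Delta w=w$ in $\Omega$.

Near $\partial D$ we have $w=u(R-\delta)$, and the equation forces $k=1/R$. So $D$ is a disk of radius $R$, say centered at the origin. Let $x_0$ be the center of $H$. If $x_0\ne0$, then $w\equiv1$ on the nonempty open subset $\{|x|<\rho<|x-x_0|\}$ of $\Omega$, which is incompatible with $\Delta w=w$. Hence $\Omega=\{a<|x|<R\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $a\mapsto\lambda_\beta(A_a)$ is upper semicontinuous on $[0,\infty)$, being an infimum of continuous functions. It tends to $-\infty$ as $a\to\infty$, because $\lambda_\beta(A_a)\le\beta P(A_a)/|A_a|$. So the maximum in \eqref{ineq} is attained. It remains to show that, if $\Omega$ is neither a disk nor a concentric annulus, then $\lambda_\beta(\Omega)<\lambda_\beta(A_a)$ for some $a\ge0$.

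Let $\varrho=\sqrt{|\Omega|/\pi}$. For $|\beta|\varrho<4$ the claim holds with $a=0$, by \cite[Theorem 1.1]{DSZ}. Let then $|\beta|\varrho\ge4$. We may assume that $\lambda_\beta(\Omega)\ge\lambda_\beta(A_0)$. Write $\lambda_\beta(\Omega)=-\mu^2$ and $\lambda_\beta(A_0)=-\mu_0^2$, with $0<\mu\le\mu_0$, and set $\alpha=|\beta|/\mu$.

The test function $e^{|\beta|x_1}$ and the divergence theorem give $\alpha<1$. The increasing function $g_0=I_1/I_0$ satisfies $\mu_0g_0(\mu_0\varrho)=|\beta|$, and $g_0(4.5)=0.8803\ldots$. As $4.5\,g_0(4.5)<4$, we have $\mu_0\varrho>4.5$, and so $\alpha\ge g_0(\mu_0\varrho)>0.88$.

The dilated domain $\mu\Omega$ has $\lambda_{-\alpha}(\mu\Omega)=-1$. By Theorem \ref{dual}, $|\mu\Omega|>m$. Take a disk or annulus attaining the minimum in \eqref{defm}, with radial solution $u$, and enlarge its outer radius to a value $R'$ for which the area equals $|\mu\Omega|$. On the resulting set $S$, for every $v\not\equiv0$,
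\[
\int_S(|\nabla v|^2+v^2)-\alpha\int_{\partial S}v^2=\int_Su^2\Bigl|\nabla\frac vu\Bigr|^2+\bigl(g(R')-\alpha\bigr)\int_{\{|x|=R'\}}v^2>0,
\]
because $g(R')>\alpha$. Thus $\lambda_{-\alpha}(S)>-1$, and $\mu^{-1}S$ is the required set $A_a$.
\end{proof}

\section{Further remarks}\label{remarks}

Inequality \eqref{ineq} extends to bounded Lipschitz domains. Approximate $\Omega$ by smooth domains $\Omega_j$ whose boundaries, in local charts, are uniformly Lipschitz graphs converging in $W^{1,1}$. The normalized first eigenfunctions have extensions that are bounded in $H^1(\R^2)$. Passing to a weak limit in \eqref{robin} gives $\lambda_\beta(\Omega)\le\liminf_j\lambda_\beta(\Omega_j)$, while the right-hand side of \eqref{ineq} is upper semicontinuous in the area. We have characterized the equality case only for $C^2$ domains. We also do not claim that the optimal inner radius is unique, which is now a question about Bessel functions alone.

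In dimension $n\ge3$, the conjecture of \cite{AFK} that balls and spherical shells are the maximizers at fixed volume is not addressed here. Our argument uses the plane in two essential places. Theorem \ref{parallel}(i)--(ii) rests on the Gauss--Bonnet formula, which makes the loss in \eqref{const} linear in the perimeter. Inequality \eqref{centers} converts an isoperimetric deficit into an oscillation of the curvature with a universal constant. An extension to higher dimension along these lines would need a substitute for both.

\end{document}
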